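\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{corr}[prop]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dep}{dep}

\title[Prescribed bounces in the presence of eclipses]{Closed billiard trajectories with prescribed bounces in the presence of eclipses}
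\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the primitive closed trajectories of a dispersing billiard in any dimension, without the non-eclipse condition. For almost every finite family of strictly convex obstacles in $\R^d$, either there are finitely many such trajectories, or the number of those of length at most $t$ is asymptotic to $m\e^{ht}/(ht)$ for some integer $m\geq 1$. We also count the trajectories with a prescribed number of bounces on some of the obstacles. The same results hold on the torus when the horizon is finite.
\end{abstract}

\maketitle

\section*{Introduction}

Let $d\geq 2$ and let $\Gamma$ be either $\{0\}$ or $\Z^d$. Consider compact convex bodies $D_1,\dots,D_r\subset\R^d$ whose boundaries are smooth and have positive principal curvatures. The sets $D_i+\lambda$, $\lambda\in\Gamma$, are called \emph{obstacles}. We say that $\mathbf B=\{D_1,\dots,D_r\}$ is a \emph{table} if the obstacles are pairwise disjoint and if, in the case $\Gamma=\Z^d$, every line meets the interior of an obstacle (finite horizon). The billiard takes place in $\R^d/\Gamma$, outside the obstacles. We write $\Pc_{\mathbf B}$ for the set of its oriented primitive closed trajectories, and $\tau(\gamma)$ for the length of $\gamma$.

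Suppose for a moment that $\Gamma=\{0\}$, that $r\geq3$, and that no obstacle meets the convex hull of two others. Under this \emph{non-eclipse condition}, Morita \cite{Mor} proved in the plane that
\begin{equation}\label{eq:morita}
\sharp\{\gamma\in\Pc_{\mathbf B}~:~\tau(\gamma)\leq t\}\sim\frac{\e^{ht}}{ht},\quad t\to\infty,
\end{equation}
for some $h>0$; see \cite{CP} for references in higher dimension. For planar tables with $r\geq4$, Chaubet \cite{Cha} then showed that the number of those $\gamma$ which bounce exactly $n$ times on a given obstacle is asymptotic to
\begin{equation}\label{eq:chaubet}
\frac{(ct)^n}{n!}\,\frac{\e^{h't}}{h't},
\end{equation}
where $c>0$ and $h'$ is the exponent of the remaining obstacles. Both proofs use that the trapped trajectories stay away from tangencies, so that they are coded by a subshift of finite type. Once eclipses are allowed, the list of forbidden itineraries may be infinite, and it depends on the obstacles in a very unstable way.

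In this paper we remove the non-eclipse condition in every dimension, for almost every table. To say what this means, we identify a table with its support function $H\in C^\infty(\Sph)$, where $\Sph=\{1,\dots,r\}\times S^{d-1}$ and $H(i,n)=\max_{x\in D_i}\la x,n\ra$. Tables form an open subset of $C^\infty(\Sph)$. A \emph{brick} is a family of tables
$$
H_a=H+\sum_{k\in\N}a_kf_k,\qquad a\in Q=[-1,1]^\N,
$$
where $\sum_k\|f_k\|_{C^j}<\infty$ for every $j$ and the $f_k$ span a dense subspace of $C^\infty(\Sph)$. For instance, the $f_k$ may be the spherical harmonics multiplied by rapidly decreasing constants. We equip $Q$ with the product topology and with the product $\mathbb P$ of the uniform laws. A property holds for \emph{almost every table} if, in every brick, it holds for $\mathbb P$-almost every $a$. Every table is the center of arbitrarily small bricks, so such a property holds on a $C^\infty$ dense set.

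\begin{theo}\label{thm:pot}
For almost every table, either $\Pc_{\mathbf B}$ is finite, or there are $h>0$ and an integer $m\geq1$ such that
$$
\sharp\{\gamma\in\Pc_{\mathbf B}~:~\tau(\gamma)\leq t\}\sim m\,\frac{\e^{ht}}{ht},\quad t\to\infty.
$$
In the second case, the function $\zeta_{\mathbf B}(s)=\prod_{\gamma\in\Pc_{\mathbf B}}(1-\e^{-s\tau(\gamma)})^{-1}$ extends meromorphically, without zeros, to a half-plane $\Re s>h-\varepsilon$ with $\varepsilon>0$. Its only pole with $\Re s\geq h$ is $s=h$, and this pole has order $m$. If $\Gamma=\Z^d$, only the second case occurs.
\end{theo}

Now \emph{mark} some of the bodies $D_i$, let $b(\gamma)$ be the number of bounces of $\gamma$ on marked obstacles, and set
$$
N(n,t)=\sharp\{\gamma\in\Pc_{\mathbf B}~:~\tau(\gamma)\leq t,~b(\gamma)=n\}.
$$

\begin{theo}\label{thm:main}
For almost every table the following holds. If infinitely many $\gamma\in\Pc_{\mathbf B}$ satisfy $b(\gamma)=0$, then there are $h,\varepsilon>0$ and an integer $m\geq1$ such that, as $t\to\infty$,
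$$
N(0,t)\sim m\,\frac{\e^{ht}}{ht},
$$
and such that for each $n\geq1$, either $N(n,t)=O(\e^{(h-\varepsilon)t})$ or
$$
N(n,t)\sim c_n\,t^{k_n-1}\e^{ht}
$$
for some $c_n>0$ and some integer $1\leq k_n\leq mn$. If $m=1$, there is $c\geq0$ such that
$$
N(n,t)=\left(\frac{(ct)^n}{n!}+o(t^n)\right)\frac{\e^{ht}}{ht},\qquad n\geq1.
$$
\end{theo}

In contrast with (\ref{eq:chaubet}), the exponent $h$ may depend on the marked obstacles, since they can block trajectories running between the other ones. The bound $O(\e^{(h-\varepsilon)t})$ accounts for marked obstacles which are hidden from the chaotic part of the table.

These theorems say nothing about an individual table, such as a given family of balls. We do not prove that $m=1$, and we give no error term.

The proof starts from a subshift of finite type $\Sigma$ which contains the itineraries of all tables near a given one. To each $\omega\in\Sigma$ we attach a virtual trajectory, which is allowed to enter the obstacles slightly. It depends smoothly on the table, even across tangencies. The true itineraries are then described by the inequalities $G(\sigma^j\omega,H)\geq0$, $j\in\Z$, for a function $G$ which is H\"older in $\omega$. The main geometric step is to show that, at every table, no tangency persists to infinite order under perturbation. The difficulty is that a trajectory may return infinitely often to the place where the boundary is perturbed, and the effects of these returns may cancel. We isolate one flight by making the curvature very large at its two ends. A first moment estimate then shows that, for almost every table, the words on which the sign of $G$ is undecided are exponentially rare. This lets us cut itineraries into blocks which can be glued freely, and the counting is done with a transfer operator.

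\subsection*{Related works}
Under the non-eclipse condition, zeta functions of open billiards extend meromorphically to the whole plane, see Chaubet--Petkov \cite{CP} and the references therein. The forbidden words created by eclipses in the plane were studied by Hansen \cite{Han}, and a trace formula at a closed grazing trajectory was recently proved by Kangabire \cite{Kan}. For finite horizon tables on the two-torus, the measure of maximal entropy of the collision map was constructed by Baladi--Demers \cite{BD} under a sparse recurrence assumption, and by Climenhaga--Day \cite{CD} in general; see also the survey \cite{DL}. In arbitrary dimension, exponential upper bounds on the number of periodic orbits are due to Stoyanov \cite{Sto} and Burago--Ferleger--Kononenko \cite{BFK}. Araujo--Lima--Poletti \cite{ALP} gave a lower bound in terms of the entropy of the Liouville measure, when this measure is hyperbolic and mixing. For $d\geq3$ we know of no published asymptotic formula which allows tangent trapped rays.

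The principle that singularities of small entropy do not obstruct counting goes back to Hofbauer and was developed by Buzzi \cite{Buz}. Bricks of perturbations are used as in Kaloshin--Hunt \cite{KH}. The spectral arguments of \S\ref{sec:zeta} follow Ruelle, Haydn \cite{Hay} and Parry--Pollicott \cite{PP}, and Delange's theorem is applied as in \cite{Cha}.

\subsection*{Organization of the paper}
The linearized reflection law is studied in \S\ref{sec:prelim}. In \S\ref{sec:virtual} we build the virtual orbits and rule out persistent tangencies. The exceptional tables are removed in \S\ref{sec:apriori}. In \S\ref{sec:cut} we cut the itineraries into blocks, and in \S\ref{sec:zeta} we continue the zeta function. Both theorems are deduced in \S\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

In this section we introduce itineraries and we prove a form of hyperbolicity which is uniform up to tangencies.

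\subsection{Orbits and itineraries}
An \emph{orbit} is a sequence of points $x_j\in\partial K_j$, $j\in\Z$, where the $K_j$ are obstacles with $K_j\neq K_{j+1}$, such that the segments $[x_j,x_{j+1}]$ meet the interior of no obstacle and
$$
e_j=S_je_{j-1},\qquad\text{where}\quad \ell_j=|x_{j+1}-x_j|,\quad e_j=(x_{j+1}-x_j)/\ell_j.
$$
Here $n_j$ is the outward unit normal at $x_j$ and $S_j$ is the orthogonal reflection in $n_j^\perp$. Thus
$$
e_j-e_{j-1}=\mu_jn_j,\qquad \mu_j=2\la e_j,n_j\ra\geq0.
$$
We allow $\mu_j=0$, so a point of tangency may or may not be listed among the $x_j$. Orbits are taken modulo $\Gamma$.

The lengths $\ell_j$ lie in an interval $[L^{-1},L]$, locally uniformly in the table. Hence the pairs $\omega_j=(K_j,K_{j+1})$, modulo $\Gamma$, belong to a finite alphabet. We call $\omega=(\omega_j)$ the \emph{itinerary} of the orbit. We denote by $X(H)$ the set of itineraries of the table $H$, and by $\sigma$ the shift. The conditions defining an orbit are closed. So if $H^{(k)}\to H$, any sequence of orbits of the tables $H^{(k)}$ has a subsequence which converges term by term to an orbit of $H$. We refer to this as \emph{compactness}. In particular $X(H)$ is a subshift.

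No line misses the interiors of the obstacles while touching them along an unbounded set. This has two consequences. First, by compactness, there are $N_0,c_0>0$ such that along every orbit
\begin{equation}\label{eq:turn}
\max_{i\leq j<i+N_0}\mu_j\geq c_0,\qquad i\in\Z.
\end{equation}
Second, a segment which misses the interiors cannot contain two distinct boundary points which are congruent modulo $\Gamma$, since its translates would cover such a line.

\begin{lemm}\label{lem:inj}
An orbit is determined by its itinerary.
\end{lemm}

\begin{proof}
Let $(x_j)$ and $(x_j')$ be two orbits lying on the same obstacles. The sequence $q_j=\la e_j-e_j',x_j-x_j'\ra$ is bounded, and
$$
q_{j+1}-q_j=\tfrac12(\ell_j+\ell_j')|e_j-e_j'|^2+\la\mu_{j+1}n_{j+1}-\mu'_{j+1}n'_{j+1},\,x_{j+1}-x'_{j+1}\ra .
$$
The last term is nonnegative by convexity. Hence $\sum|e_j-e_j'|^2<\infty$, so the nondecreasing sequence $q_j$ tends to $0$ at both ends. It therefore vanishes, and $e_j=e_j'$ for all $j$. When $\mu_j>0$ this gives $n_j=n_j'$, hence $x_j=x_j'$. The other points are then the contact points of the same lines with the same obstacles.
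\end{proof}

\subsection{The linearized reflection law}
We extend functions on $\Sph$ by homogeneity of degree one, and we omit the index of the body. The point of the boundary with normal $n$ is $\nabla H(n)$, up to the translation by $\Gamma$, and $\nabla^2H(n)$ is positive definite on $n^\perp$.

Fix a sequence of obstacles $K_j$, coded by $\omega$, and let $v\in\ell^\infty=\ell^\infty(\Z,\R^d)$ have all its terms close to the unit sphere. Put $n_j=v_j/|v_j|$, let $x_j\in\partial K_j$ be the point with normal $n_j$, and define $\ell_j,e_j,S_j,\mu_j$ as above. The reflection law is the equation $F_\omega(v,H)=0$, where
$$
F_\omega(v,H)_j=|v_j|\,e_j-S_je_{j-1}.
$$
Note that this equation forces $|v_j|=1$. We differentiate $F_\omega$ at an orbit, in the direction $\delta H=f$ and $\delta v_j=u_j=\nu_j+t_jn_j$ with $\nu_j\perp n_j$. Let $R_j=\nabla^2H(n_j)$ and let $\Pi_j$ be the orthogonal projection on $e_j^\perp$. We find
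\begin{equation}\label{eq:lin}
\begin{gathered}
\delta x_j=R_j\nu_j+\nabla f(n_j),\qquad \delta e_j=\ell_j^{-1}\Pi_j(\delta x_{j+1}-\delta x_j),\\
\delta F_j=t_je_j+\delta e_j-S_j\delta e_{j-1}-W_j\nu_j,\qquad W_j\nu=\mu_j\nu-2\la e_j,\nu\ra n_j\in e_j^\perp .
\end{gathered}
\end{equation}
These formulas make sense for any sequence $R=(R_j)$ of positive symmetric operators on the spaces $n_j^\perp$. We denote by $A(R)$ the tridiagonal operator $u\mapsto\delta F$ obtained for $f=0$, and by $R_j^{\min}$ the least eigenvalue of $R_j$.

\begin{lemm}\label{lem:linear}
Fix a table and $0<R_-\leq R_+$. There are $C>0$ and $\theta\in\left]0,1\right[$ such that, for every orbit and every sequence with $R_-\leq R_j\leq R_+$, the operator $A(R)$ is invertible on $\ell^\infty$, and its inverse is given by a matrix with
$$
\|A(R)^{-1}_{ij}\|\leq C\theta^{|i-j|}.
$$
Moreover $(\mu_j+R_j^{\min})|\nu_j|\leq C'\|A(R)u\|_{\ell^\infty}$ for all $j$ and all $u\in\ell^\infty$, with $C'$ independent of $R_-$.
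\end{lemm}

\begin{proof}
Let $u\in\ell^\infty$. Then $(A(R)u)_j=t_je_j+s_j$ with $s_j\in e_j^\perp$. Set $J_j=\Pi_jR_j\nu_j$. Since $S_j$ fixes $R_j\nu_j$, we also have $J_j=S_j\Pi_{j-1}R_j\nu_j$. If we identify $e_{j-1}^\perp$ with $e_j^\perp$ through $S_j$, we get
\begin{equation}\label{eq:jacobi}
s_j=\frac{J_{j+1}-J_j}{\ell_j}-\frac{J_j-J_{j-1}}{\ell_{j-1}}-W_j\nu_j,\qquad \la W_j\nu_j,J_j\ra=\mu_j\la\nu_j,R_j\nu_j\ra\geq\frac{\mu_j}{R_+}|J_j|^2.
\end{equation}
Fix $i$ and put $Y_j=\theta^{|j-i|}J_j$. Pairing (\ref{eq:jacobi}) with $\theta^{2|j-i|}J_j$ and summing by parts, we obtain
$$
\sum_j\frac{|Y_{j+1}-Y_j|^2}{\ell_j}+\sum_j\frac{\mu_j}{R_+}|Y_j|^2\leq\sum_j\theta^{|j-i|}|s_j||Y_j|+L\frac{(1-\theta)^2}{\theta}\sum_j|Y_j|^2 .
$$
By (\ref{eq:turn}) the left side is at least $c\sum|Y_j|^2$ for some $c>0$. For $\theta$ close to $1$ the last term is absorbed. Using (\ref{eq:jacobi}) once more, we get
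$$
|J_i|+|W_i\nu_i|\leq C\sum_j\theta^{|j-i|}|s_j|,
$$
with $C$ and $\theta$ independent of $R_-$. We have $\mu_i|\nu_i|\leq|W_i\nu_i|$ and $2|\la e_i,\nu_i\ra|\leq|W_i\nu_i|$. The identity $\la R_i\nu_i,\nu_i\ra=\la J_i,\nu_i\ra+\la R_i\nu_i,e_i\ra\la e_i,\nu_i\ra$ then yields $R_i^{\min}|\nu_i|\leq|J_i|+R_+|W_i\nu_i|$. This proves the last assertion, as well as the estimate
$$
|u_i|\leq C\sum_j\theta^{|j-i|}|(A(R)u)_j|,
$$
where $C$ now depends on $R_-$. It remains to prove surjectivity. If $u$ is supported in $[-n,n]$, the argument only uses the equations with index in $[-n,n]$. These square systems are therefore invertible with uniform bounds, and we let $n\to\infty$.
\end{proof}

\section{Virtual orbits}\label{sec:virtual}

In this section we describe the itineraries of all tables close to a given table $H^0$ by finitely many inequalities, and we show that these inequalities are never degenerate.

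\subsection{Construction}

\begin{prop}\label{prop:virtual}
There are a neighborhood $\Uc$ of $H^0$ in $C^\infty(\Sph)$, a subshift of finite type $\Sigma$, constants $C_0>0$ and $\theta\in\left]0,1\right[$, and real functions $\tau,g_1,\dots,g_q$ on $\Sigma\times\Uc$ with the following properties. We write $G=\min_ig_i$.
\begin{enumerate}
\item The functions $\tau,g_1,\dots,g_q$ are smooth in $H$. Their derivatives are continuous multilinear forms on $C^\infty(\Sph)$, bounded uniformly for $\omega\in\Sigma$ and $H$ in a bounded subset of $\Uc$.
\item If $\omega$ and $\omega'$ agree on $[-n,n]$, their values at $(\omega,H)$ and $(\omega',H)$ differ by at most $C_0\theta^n$.
\item For $H\in\Uc$ we have $X(H)=\{\omega\in\Sigma~:~G(\sigma^j\omega,H)\geq0\text{ for all }j\in\Z\}$. If $\omega\in X(H)$, then $\tau(\omega,H)=\ell_0$, and the orbit has a tangency if and only if $G(\sigma^j\omega,H)=0$ for some $j$.
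\end{enumerate}
\end{prop}

\begin{proof}
Let $M$ be large and let $\Sigma$ be the set of sequences all of whose subwords of length $2M+1$ occur in $X(H^0)$. For each such word we choose an orbit of $H^0$ which realizes it. Given $\omega\in\Sigma$ and $j\in\Z$, let $\gamma^{(j)}$ be the orbit chosen for $\omega_{j-M}\cdots\omega_{j+M}$, indexed accordingly, and let $v^\omega_j$ be its normal at time $j$. By Lemma \ref{lem:inj} and compactness, for each fixed $k$ the distance between $v^\omega_{j+k}$ and the normal of $\gamma^{(j)}$ at time $j+k$ tends to $0$ as $M\to\infty$, uniformly in $\omega$ and $j$. In particular $\|F_\omega(v^\omega,H^0)\|_{\ell^\infty}\to0$.

We claim that there are $\eta,C>0$ and $\theta<1$ with the following property for all large $M$. Every tridiagonal operator $\bar A$ whose entries are within $\eta$ of those of $\partial_vF_\omega(v^\omega,H^0)$ is invertible, and
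\begin{equation}\label{eq:decay}
\|\bar A^{-1}_{ij}\|\leq C\theta^{|i-j|}.
\end{equation}
Indeed, let $A^{(j)}$ be the linearization along $\gamma^{(j)}$, let $\theta^2$ be the rate given by Lemma \ref{lem:linear}, and set $B_{ij}=(A^{(j)})^{-1}_{ij}$. Then $(\bar AB-1)_{ij}=\sum_k(\bar A-A^{(j)})_{ik}B_{kj}$. This is always $O(\theta^{2|i-j|})$, and it is $O((\eta+o(1))\theta^{2|i-j|})$ as $M\to\infty$ when $i-j$ is fixed. So $\bar AB-1$ has norm less than $1/2$ in the Banach algebra of matrices with norm $\sum_k\theta^{-|k|}\sup_{i-j=k}\|a_{ij}\|$. Hence $\bar A$ has a right inverse in this algebra. The matrix with entries $(A^{(i)})^{-1}_{ij}$ gives a left inverse in the same way.

By the contraction principle there is $\eta'>0$, as small as we wish, such that for $M$ large and then $\Uc$ small, the equation $F_\omega(v,H)=0$ has a unique solution $v(\omega,H)$ with $\|v-v^\omega\|_{\ell^\infty}\leq\eta'$. We call it the \emph{virtual orbit} of $\omega$. It is equivariant under the shift. By the implicit function theorem it is smooth in $H$, with the bounds stated in (1).

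Suppose that $\omega$ and $\omega'$ agree on $[-n,n]$, with $n>M$. Let $\tilde v$ be equal to $v(\omega',H)$ for $|j|\leq n-M$ and to $v(\omega,H)$ elsewhere. Then $F_\omega(\tilde v,H)$ is bounded and vanishes for $|j|<n-M$. It equals $\bar A(\tilde v-v(\omega,H))$, where $\bar A$ is an average of linearizations. So (\ref{eq:decay}) gives $|v(\omega,H)_j-v(\omega',H)_j|\leq C\theta^n$ for $j=0,1$.

We set $\tau=\ell_0$ and $g_1=\mu_0$, computed on the virtual orbit. Next fix a small $\eta_0>0$ depending only on $H^0$; we may assume that $\eta'$ is much smaller. Consider the obstacles $K\neq K_0,K_1$ which, for the table $H^0$, are within distance $\eta_0$ of the segment $[x_0,x_1]$ defined by $v^\omega$. Their list is bounded in length and depends on finitely many letters of $\omega$. To each of them we attach its \emph{clearance}, that is, the minimum along the virtual segment $[x_0,x_1]$ of the signed distance to $\partial K$. The virtual segment is close to a true one, and its ends are far from $K$. The minimum is thus attained at an interior point close to $\partial K$, and it is nondegenerate because $\partial K$ has positive curvature. Hence the clearance is smooth. We take the clearances as $g_2,\dots,g_q$, completing the list with the constant $1$. Then (1) and (2) hold.

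A virtual orbit is a true orbit exactly when all the $\mu_j$ and all the clearances are nonnegative. Conversely, by compactness, if $\Uc$ is small then every orbit of $H\in\Uc$ has an itinerary $\omega\in\Sigma$ and has normals within $\eta'$ of $v^\omega$. It is therefore the virtual orbit of $\omega$. This proves (3).
\end{proof}

\subsection{No tangency is persistent}

\begin{prop}\label{prop:nonflat}
Let $\omega\in X(H^0)$ and $1\leq i\leq q$. Then $g=g_i(\omega,\cdot)$ does not vanish to infinite order at $H^0$.
\end{prop}

\begin{proof}
Assume that it does. Let $(x_j)$ be the orbit of $H^0$ with itinerary $\omega$, and let $v^0=(n_j)$. Since $g(H^0)=0$, this orbit is tangent to an obstacle at a point $y$, with normal $n_y$. If $g=\mu_0$ then $y=x_0$. If $g$ is a clearance, then $y=(1-c)x_0+cx_1$ with $0<c<1$.

Let $x_p$ and $x_{p'}$ be the last point before $y$ and the first point after $y$ at which $\mu_j>0$. The points $x_p,\dots,x_{p'}$ and $y$ lie on one segment which misses the interiors. So distinct ones among them define distinct points of $\Sph$. Choose $\psi\in C^\infty(\Sph)$ equal to $1$ near the point defined by $y$ and to $0$ near the other ones.

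For $t<1$, put $R_j^t=(1-t)R_j$ if $x_j$ is congruent to $x_p$ or to $x_{p'}$ modulo $\Gamma$, and $R^t_j=R_j$ otherwise. By Lemma \ref{lem:linear}, the system (\ref{eq:lin}) with $R^t$ in place of $R$, with $f=\psi$ and with $\delta F=0$ has a unique bounded solution $u^t$. This solution is real analytic in $t$, because $A(R^t)$ is affine in $t$. Let $\Lambda(t)$ be the corresponding first variation of $g$, namely
$$
\Lambda(t)=\delta\mu_0=2\la\delta e_0,n_0\ra+2\la e_0,\nu_0\ra\qquad\text{or}\qquad\Lambda(t)=\la(1-c)\delta x_0+c\,\delta x_1,n_y\ra-1
$$
according to the case.

We first show that $\Lambda\equiv0$. For $j=p,p'$, let $\pi_j$ be the orthogonal projection on $n_j^\perp$, and take $\varphi_j\in C_c^\infty(n_j^\perp)$ with $\varphi_j(\xi)=-\frac12\la R_j\xi,\xi\ra$ near $0$. For small $\rho>0$, define $f_\rho\in C^\infty(\Sph)$ by $f_\rho(n)=\rho^2\varphi_j(\pi_jn/\rho)$ near the point defined by $x_j$, $j=p,p'$, and by $0$ elsewhere. Consider
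$$
F^\rho(u,t,\epsilon)=\rho^{-1}F_\omega\bigl(v^0+\rho u,~H^0+tf_\rho+\epsilon\rho\psi\bigr).
$$
We have $\nabla^kf_\rho=O(\rho^{2-k})$. So the displacement of each $x_j$, divided by $\rho$, has all its derivatives in $(u_j,t,\epsilon)$ bounded near the origin, uniformly in $j$ and $\rho$. The same is then true of $F^\rho$. Moreover $F^\rho(0,0,0)=0$ and $\partial_uF^\rho(0,0,0)=A(R)$. The implicit function theorem gives a solution $u^\rho(t,\epsilon)$ of $F^\rho=0$ with $u^\rho(0,0)=0$. It is defined on a neighborhood of $(0,0)$ which does not depend on $\rho$, and all its derivatives are bounded uniformly in $\rho$.

Let $g^\rho(t,\epsilon)$ be $\rho^{-1}$ times the value of $\mu_0$, or of the clearance, on this solution. Since $f_\rho$ vanishes near $n_y$, the family $g^\rho$ is bounded in $C^\infty$. For fixed $\rho$, it coincides near $(0,0)$ with $\rho^{-1}g(H^0+tf_\rho+\epsilon\rho\psi)$. Hence each $g^\rho$ vanishes to infinite order at $(0,0)$.

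Now let $\rho\to0$, with $j$ fixed and $u_j$ small. If $x_j$ is not congruent to $x_p$ or $x_{p'}$, then $f_\rho$ eventually vanishes on a fixed neighborhood of $n_j$. Otherwise $\rho^{-1}\nabla f_\rho(n_j+\rho u_j)\to-R_j\nu_j$. In both cases the displacement of $x_j$, divided by $\rho$, tends to $R_j^t\nu_j+\epsilon\nabla\psi(n_j)$, uniformly in $u_j$. Therefore, for small $(t,\epsilon)$, every term by term limit of $u^\rho(t,\epsilon)$ is a bounded solution of the linear system, and so it equals $\epsilon u^t$. It follows that $g^\rho(t,\epsilon)\to\epsilon\Lambda(t)$ pointwise near $(0,0)$, hence in $C^\infty$. Thus $\Lambda$ vanishes to infinite order at $0$. By analyticity $\Lambda(t)=0$ for all $t<1$.

We now let $t\to1$. The sequence $A(R^t)u^t$ does not depend on $t$. By the last assertion of Lemma \ref{lem:linear}, the vectors $\nu_j$ with $p\leq j\leq p'$ stay bounded: indeed $\mu_p,\mu_{p'}>0$, and $R^t_j=R_j$ for $p<j<p'$. We pass to a limit along a subsequence. In this limit $\delta x_p=\delta x_{p'}=0$. Let $w_j$ be the projection of $\delta x_j$ on $e_p^\perp$. For $p<j<p'$ we have $\mu_j=0$, so (\ref{eq:lin}) and Euler's identity give
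$$
\frac{w_{j+1}-w_j}{\ell_j}-\frac{w_j-w_{j-1}}{\ell_{j-1}}=\delta\mu_j\,n_j,\qquad\la w_j,n_j\ra=\psi(n_j).
$$
Since $w_p=w_{p'}=0$, a summation by parts yields
$$
\sum_{p\leq j<p'}\frac{|w_{j+1}-w_j|^2}{\ell_j}=-\sum_{p<j<p'}\delta\mu_j\,\psi(n_j).
$$
If $g=\mu_0$, the right side is $-\lim\Lambda(t)=0$. Then all the $w_j$ vanish, which contradicts $\la w_0,n_0\ra=1$. If $g$ is a clearance, the right side vanishes by the choice of $\psi$. Again all the $w_j$ vanish, and $\lim\Lambda(t)=-1$. This is also a contradiction.
\end{proof}

From now on we fix a brick, and we write $a$ in place of $H_a$.

\begin{corr}\label{cor:sublevel}
Every $a^0\in Q$ has a neighborhood $V$ on which Proposition \ref{prop:virtual} applies, with a subshift $\Sigma$ such that for some $C,\delta>0$,
\begin{equation}\label{eq:sublevel}
\mathbb P\{a\in V~:~|G(\omega,a)|\leq\epsilon\}\leq C\epsilon^\delta,\qquad\omega\in\Sigma,\quad\epsilon>0.
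\end{equation}
\end{corr}

\begin{proof}
The $f_k$ span a dense subspace. So by Proposition \ref{prop:nonflat}, for each $\omega\in X(a^0)$ and each $i$ there is a finite multi-index $\mathbf k$, possibly zero, with $\partial_a^{\mathbf k}g_i(\omega,a^0)\neq0$. This derivative is continuous in $(\omega,a)$, since $g_i$ is continuous and its higher derivatives are bounded. It is thus bounded away from zero on the product of a cylinder containing $\omega$ and a box $V$ around $a^0$. Finitely many cylinders cover $X(a^0)$. We replace $\Sigma$ by the subshift of finite type formed by the sequences all of whose shifts lie in their union. By compactness it still contains $X(a)$ for $a\in V$, if $V$ is small.

By a theorem of Carbery--Christ--Wright \cite{CCW}, a smooth function $u$ on a finite dimensional box with $|\partial^{\mathbf k}u|\geq1$ satisfies $\mathrm{Leb}\{|u|\leq\epsilon\}\leq C\epsilon^\delta$, where $C,\delta>0$ depend only on $\mathbf k$ and on the box. We apply this to each $g_i$, in the variables which occur in $\mathbf k$, and we conclude by Fubini's theorem.
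\end{proof}

Since $Q$ is compact, it suffices to prove the theorems for almost every $a\in V$. We increase $M$ and $L$ so that $\Sigma$ is defined by its words of length $2M+1$ and $L^{-1}\leq\tau\leq L$.

\section{A priori bounds}\label{sec:apriori}

In this section we remove the exceptional parameters. Let $\Wc(a)$ be the set of finite words, including the empty one, which occur in $X(a)$. For a word $w$ of $\Sigma$, let $|w|$ be its number of letters, let $b(w)$ be the number of its letters $(K,K')$ with $K$ marked, and set
$$
\ell_a(w)=\min\Bigl\{\sum_{0\leq j<|w|}\tau(\sigma^j\omega,a)~:~\omega\in\Sigma,~\omega_0\cdots\omega_{|w|-1}=w\Bigr\},\qquad p_{s,z}(w)=z^{b(w)}\e^{-s\ell_a(w)},
$$
with the convention $0^0=1$. For $s,z\geq0$ we have $p_{s,z}(ww')\leq p_{s,z}(w)p_{s,z}(w')$.

A word $w\in\Wc(a)$ of length $2n+1$ is \emph{critical} if $G(\omega,a)\leq0$ for some $\omega\in\Sigma$ with $\omega_{-n}\cdots\omega_n=w$. Since $G\geq0$ at another point of this cylinder, we then have $|G(\cdot,a)|\leq C_0\theta^n$ on the whole cylinder.

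\begin{prop}\label{prop:rare}
There is $\kappa>0$ such that for almost every $a\in V$ and all rational $s,z>0$,
$$
\sum_{w\in\Wc(a)}p_{s,z}(w)<\infty\quad\Longrightarrow\quad\sum_{w\ \mathrm{critical}}\e^{\kappa|w|}p_{s,z}(w)<\infty.
$$
\end{prop}

\begin{proof}
Define $\kappa$ by $\e^{2\kappa}\theta^\delta=1$. For each word $w$ of $\Sigma$ of odd length, fix $\omega^w\in\Sigma$ with central word $w$. Let $B$ run over a countable basis of open subsets of $V$, and put
$$
\Wc(B)=\bigcup_{a\in B}\Wc(a),\qquad p^B_{s,z}(w)=\sup_{a\in B}z^{b(w)}\e^{-s\ell_a(w)}.
$$
Suppose that
\begin{equation}\label{eq:box}
\sum_{w\in\Wc(B)}p^B_{s,z}(w)<\infty.
\end{equation}
Then by (\ref{eq:sublevel}) the function
$$
a\longmapsto\sum_{n\geq0}~\sum_{w\in\Wc(B),\ |w|=2n+1}\e^{\kappa|w|}\,p^B_{s,z}(w)\,\mathbf 1\bigl\{|G(\omega^w,a)|\leq C_0\theta^n\bigr\}
$$
is integrable on $B$. It bounds the sum over critical words, which is therefore finite for almost every $a\in B$. We remove these null sets for all the triples $(B,s,z)$ which satisfy (\ref{eq:box}).

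It remains to check that if $\sum_{\Wc(a)}p_{s,z}<\infty$, then (\ref{eq:box}) holds for some $B\ni a$. Choose $n_0\geq1$ such that the words of $\Wc(a)$ of length $n_0$ have total weight less than $1$. By compactness, $\Wc(B)$ and $\Wc(a)$ have the same words of length $n_0$ when $B$ is small. Their total weight for $p^B_{s,z}$ is still less than $1$ if $B$ is small enough. Since $p^B_{s,z}$ is submultiplicative and $\Wc(B)$ is stable under taking subwords, (\ref{eq:box}) follows.
\end{proof}

\begin{lemm}\label{lem:generic}
For almost every $a\in V$, no closed trajectory has a tangency, and there is no infinite family of primitive closed trajectories with pairwise commensurable lengths.
\end{lemm}

\begin{proof}
There are countably many periodic points in $\Sigma$, so the first assertion follows from (\ref{eq:sublevel}). The length $T$ of a periodic virtual orbit is smooth in the table, and
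$$
\dd T(f)=\sum_j\la e_{j-1}-e_j,\delta x_j\ra=-\sum_j\mu_jf(n_j),
$$
where $j$ runs over one period. Let $\gamma,\gamma'$ be closed trajectories without tangency, of lengths $T,T'$, such that some reflection point of $\gamma'$ in $\R^d/\Gamma$ is not a reflection point of $\gamma$. Then $\dd T'-c\,\dd T\neq0$ for every real $c$, so $\partial_{a_k}(T'-cT)\neq0$ for some $k$. By Fubini's theorem the set $\{T'-cT=0,~\partial_{a_k}(T'-cT)\neq0\}$ is null. We remove these sets for all pairs of periodic points, all $k$ and all rational $c$. A trajectory is determined by any one of its flights, so only finitely many primitive closed trajectories have all their reflection points in a given finite set. Hence any infinite family contains a pair $\gamma,\gamma'$ as above.
\end{proof}

In the rest of the paper we fix $a$ satisfying Proposition \ref{prop:rare} and Lemma \ref{lem:generic}, and we drop it from the notation. By Lemmas \ref{lem:inj} and \ref{lem:generic}, primitive closed trajectories correspond bijectively to periodic orbits of $\sigma$ in $X$.

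\section{Cutting the itineraries}\label{sec:cut}

In this section we code most closed trajectories by the cycles of a graph with finitely many vertices and countably many edges. A word $w$ is \emph{unmarked} if $b(w)=0$. Define
$$
h=\inf\Bigl\{s\geq0~:~\sum_{w\in\Wc}p_{s,0}(w)<\infty\Bigr\}.
$$
Every word is made of unmarked words separated by marked letters. Summing a geometric series, we see that
\begin{equation}\label{eq:smallz}
\text{for every $s>h$ there is $z>0$ such that }\sum_{w\in\Wc}p_{s,z}(w)<\infty.
\end{equation}

\begin{lemm}\label{lem:zero}
If $h=0$, the set of unmarked sequences of $X$ is countable and contains finitely many periodic orbits.
\end{lemm}

\begin{proof}
Apply Proposition \ref{prop:rare} and (\ref{eq:smallz}) with $0<s<\kappa/L$. Each unmarked critical word contributes at least $1$, so there are finitely many of them. Hence for large $n$, an unmarked sequence belongs to $X$ as soon as its subwords of length $2n+1$ belong to $\Wc$. The set under consideration is thus a subshift of finite type. Its entropy is zero, and the conclusion holds for any such subshift.
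\end{proof}

We assume that $h>0$ until the end of \S\ref{sec:zeta}.

\subsection{Thin words}
Choose rational numbers $s_1\in\left]h,h+\kappa/(10L)\right[$ and $z_1\in\left]0,1\right[$ such that $Z=\sum_{\Wc}p_{s_1,z_1}$ is finite. By Proposition \ref{prop:rare} we may fix $N\geq\max(M,10)$ such that
$$
Z\sum_{w\ \mathrm{critical},\ |w|\geq2N+1}\e^{\kappa|w|}p_{s_1,z_1}(w)\leq\frac12.
$$
A word of $\Wc$ is \emph{thin} if it has at most $10N$ letters, or if at least one fifth of its letters are covered by disjoint critical subwords of length at least $2N+1$.

\begin{lemm}\label{lem:thin}
There is $s_0\in[h/2,h[$ such that $\sum_{w\ \mathrm{thin}}p_{s_0,z_1}(w)<\infty$.
\end{lemm}

\begin{proof}
A thin word with more than $10N$ letters has the form $w=u_0w_1u_1\cdots w_ku_k$, where $u_i\in\Wc$, the $w_i$ are critical of length at least $2N+1$, and $\sum|w_i|\geq|w|/5$. So the sum of $\e^{\kappa|w|/5}p_{s_1,z_1}(w)$ over these words is at most $Z\sum_{k\geq1}2^{-k}$. As $\ell(w)\leq L|w|$, we may take $s_0=\max(h/2,\,s_1-\kappa/(5L))$.
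\end{proof}

\subsection{The graph}
Let $w$ be a word of $\Wc$ or a point of $X$, indexed by an interval $I\subset\Z$. The \emph{depth} $\dep(j)$ of $j\in I$ is the least $n\geq N$ such that either $[j-n,j+n]\not\subset I$ or $w_{j-n}\cdots w_{j+n}$ is not critical. It is infinite if there is no such $n$. We call $j$ \emph{deep} if $\dep(j)>N$. In that case $[j-\dep(j),j+\dep(j)]$ is the \emph{shadow} of $j$. If we remove the two end points of a finite shadow, what remains lies in $I$ and carries a critical word of length at least $2N+1$. An index $i$ is a \emph{cut} of $w$ if $[i-N,i+N]\subset I$ and $i$ lies in no shadow.

The \emph{vertices} of our graph are the words of $\Wc$ of length $2N+1$. An \emph{edge} is a word of $\Wc$, indexed by $[-N,k+N]$ for some $k\geq1$, whose cuts are exactly $0$ and $k$. It goes from its subword on $[-N,N]$ to its subword on $[k-N,k+N]$. Its \emph{core} is its subword on $[0,k-1]$. Consecutive edges of a path are glued along their common vertex, and the core of a path is the concatenation of the cores of its edges. A vertex is regarded as a path with no edge. Only boundedly many paths have a given core, by the next lemma and its proof.

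\begin{lemm}\label{lem:graph}
\begin{enumerate}
\item Gluing the edges of a bi-infinite path gives a point of $X$ whose cuts are the junctions. In this way, primitive cycles of the graph correspond bijectively to the periodic orbits of $X$ which have a cut.
\item The core of an edge is thin. Every word of $\Wc$ is either thin, or is the core of a path preceded and followed by a thin word.
\item A periodic orbit of $X$ with no cut has a minimal period which is a thin word.
\end{enumerate}
\end{lemm}

\begin{proof}
Whether $j$ is deep depends only on the letters in $[j-N,j+N]$. Let $i<i'$ be consecutive cuts of $w$. A shadow which meets $[i,i']$ contains neither $i$ nor $i'$, so it lies strictly between them. Hence every $j\in[i,i']$ has the same depth in $w$ as in the subword on $[i-N,i'+N]$, and this subword is an edge.

Conversely, let us glue the edges of a path. Since $N\geq M$, the result is allowed in $\Sigma$. Each index $j\in[0,k]$ of an edge is the center of a word of radius $\dep(j)$ which is contained in this edge and is not critical. This word survives the gluing. So the shadows are those of the edges, and the junctions are exactly the indices which they miss. For a bi-infinite path we also get $G(\sigma^j\omega)>0$ for all $j$, so that $\omega\in X$. This proves (1).

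Let $u$ be the core of an edge, or a word with no cut, or the part of a word which precedes its first cut, or the part which starts at its last cut. All the indices of $u$, except at most $2N$, are covered by shadows which lie in $u$ once their end points are removed. Suppose that $|u|>10N$. By Vitali's covering lemma, some disjoint shadows among them have total length at least $(|u|-2N)/3\geq4|u|/15$. Removing the end points keeps a proportion at least $21/23$ of this length. So $u$ is thin, and (2) follows.

Finally let $\omega\in X$ have minimal period $k>10N$ and no cut. If some shadow has more than $k$ elements, then the word of radius $\lfloor(k-1)/2\rfloor$ with the same center is critical, and a period containing it is thin. Otherwise the shadows are arcs which cover $\Z/k\Z$. We apply Vitali's lemma on this circle, and we start the period at the beginning of one of the selected arcs. This proves (3).
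\end{proof}

For $s\geq s_0$ and $0\leq z\leq z_1$, let $P_k(s,z)$ be the sum of $p_{s,z}(\text{core of }\alpha)$ over the paths $\alpha$ with $k$ edges. By Lemmas \ref{lem:thin} and \ref{lem:graph}, $P_1$ is finite, and $P_{k+l}\leq P_kP_l$. Therefore
$$
\varrho(s,z)=\lim_kP_k(s,z)^{1/k}=\inf_kP_k(s,z)^{1/k}
$$
is finite and upper semicontinuous.

\begin{lemm}\label{lem:rho}
We have $\varrho(h,0)=1$.
\end{lemm}

\begin{proof}
A path inside a strongly connected component extends to a bi-infinite path, unless it has no edge. So its core lies in $\Wc$. Any path is made of boundedly many such paths, joined by single edges. Hence $\sum_kP_k(s,0)<\infty$ for $s>h$. For $s_0\leq s<h$ this series diverges, by Lemma \ref{lem:graph}(2), Lemma \ref{lem:thin} and the definition of $h$. Thus $\varrho(s,0)\leq1$ for $s>h$ and $\varrho(s,0)\geq1$ for $s<h$. Since $\varrho(\cdot,0)$ is log-convex, it is continuous at $h$.
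\end{proof}

\section{The zeta function}\label{sec:zeta}

In this section we continue the product
$$
\Delta(s,z)=\prod_{\gamma\in\Pc_{\mathbf B}}\bigl(1-z^{b(\gamma)}\e^{-s\tau(\gamma)}\bigr),\qquad\Re s\gg1,\quad|z|<1,
$$
across the line $\Re s=h$.

\subsection{The transfer operator}
Let $\Sigma^+$ be the set of restrictions to $[-N,\infty[$ of the points of $\Sigma$. Two points of $\Sigma^+$ are at distance $\theta^n$ if their longest common prefix has $n$ letters. By Sinai's lemma \cite[Proposition 1.2]{PP}, after increasing $\theta<1$, there is a Lipschitz function $\tau^+$ on $\Sigma^+$ such that $\tau-\tau^+$ is the coboundary of a continuous function on $\Sigma$. For a vertex $A$, let $[A]\subset\Sigma^+$ be the set of sequences which start with $A$.

Let $\alpha$ be a path from $A$ to $A'$, with core $w$. For $x\in[A']$, gluing gives a point $\alpha x\in[A]$. We set
$$
\phi_\alpha(x)=z^{b(w)}\exp\Bigl(-s\sum_{0\leq j<|w|}\tau^+(\sigma^j\alpha x)\Bigr),\qquad x\in[A'],
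$$
and $\phi_\alpha=0$ outside $[A']$. We write $|\alpha|$ for the number of edges of $\alpha$. The map $x\mapsto\alpha x$ contracts distances by $\theta^{|\alpha|}$. The sum in the exponent is $\ell(w)+O(1)$ and is uniformly Lipschitz in $x$. So the Lipschitz norm of $\phi_\alpha$ is at most $Cp_{\Re s,|z|}(w)$, locally uniformly in $s$.

By Lemma \ref{lem:rho} and semicontinuity there are $\varepsilon\in\left]0,h-s_0\right[$, $z_0\in\left]0,z_1\right[$ and $\vartheta<1$ such that $\theta\varrho(h-\varepsilon,z_0)<\vartheta$. Put $\Omega=\{\Re s>h-\varepsilon,~|z|<z_0\}$. Locally uniformly on $\Omega$ we have
\begin{equation}\label{eq:nuclear}
\theta^k\sum_{|\alpha|=k}\|\phi_\alpha\|_{\mathrm{Lip}}\leq C\vartheta^k.
\end{equation}
Hence
$$
\Mc f(x)=\Mc_{s,z}f(x)=\sum_{|\alpha|=1}\phi_\alpha(x)f(\alpha x)
$$
defines a holomorphic family of bounded operators on $\mathrm{Lip}(\Sigma^+)$.

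\begin{prop}\label{prop:zeta}
The function $\Delta$ extends holomorphically to $\Omega$. It vanishes at $(s,z)$ if and only if $1$ is an eigenvalue of $\Mc_{s,z}$. Moreover $\Delta(h,0)=0$.
\end{prop}

\begin{proof}
By Lemmas \ref{lem:thin} and \ref{lem:graph}(3), the product over the trajectories with no cut converges absolutely on $\Omega$, and it does not vanish there. By Lemma \ref{lem:graph}(1), the remaining product is the value at $\xi=1$ of
$$
E(\xi)=\exp\Bigl(-\sum_{n\geq1}\frac{\xi^n}{n}Z_n\Bigr),\qquad Z_n=\sum_{|\alpha|=n,\ \alpha\text{ closed}}\phi_\alpha(\alpha^\infty),
$$
where $\alpha^\infty$ is the fixed point of $x\mapsto\alpha x$.

For every path $\alpha$ choose a point $x_\alpha$ in the image of $x\mapsto\alpha x$, with $x_\alpha=\alpha^\infty$ if $\alpha$ is closed and $|\alpha|\geq1$. If $\alpha$ is not closed then $\phi_\alpha(x_\alpha)=0$. So $Z_n=\sum_{|\alpha|=n}\phi_\alpha(x_\alpha)$. By (\ref{eq:nuclear}), the compact operator
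$$
\mathcal K_nf=\sum_{|\alpha|=n}f(x_\alpha)\phi_\alpha
$$
satisfies $\|\Mc^n-\mathcal K_n\|\leq C\vartheta^n$. Hence the essential spectral radius of $\Mc$ is at most $\vartheta$. Near a given point of $\Omega$, choose $\vartheta'\in\left]\vartheta,1\right[$ such that the circle of radius $\vartheta'$ avoids the spectrum. Let $\Pi$ be the spectral projector for the exterior of this circle. It has finite rank and it is holomorphic in $(s,z)$.

For a path $\beta$, let $\beta'$ be $\beta$ without its last edge, and put $\lambda_\beta(f)=f(x_\beta)-f(x_{\beta'})$. The second term is omitted if $|\beta|=0$. Then $\|\lambda_\beta\|\leq C\theta^{|\beta|}$, and $f(x_\alpha)$ is the sum of the $\lambda_\beta(f)$ over the prefixes $\beta$ of $\alpha$. Also, the sum of the $\phi_\alpha$ over the paths with $n$ edges and with prefix $\beta$ is $\Mc^{n-|\beta|}\phi_\beta$. Therefore
$$
Z_n=\sum_{|\beta|\leq n}\lambda_\beta\bigl(\Mc^{n-|\beta|}\phi_\beta\bigr),\qquad\tr(\Pi\mathcal K_n)=\sum_{|\beta|\leq n}\lambda_\beta\bigl(\Pi\Mc^{n-|\beta|}\phi_\beta\bigr).
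$$
Since $\|(1-\Pi)\Mc^k\|\leq C\vartheta'^k$, the bound (\ref{eq:nuclear}) gives
$$
Z_n=\tr(\Pi\mathcal K_n)+O(\vartheta'^n)=\tr(\Pi\Mc^n)+O(\vartheta'^n),
$$
locally uniformly. So $E(\xi)$ is the product of $\det(1-\xi\Pi\Mc)$ and a function which is holomorphic in $(\xi,s,z)$ and does not vanish for $|\xi|<1/\vartheta'$. These local extensions agree, since they agree for small $\xi$. This proves the first two assertions.

At $(s,z)=(h,0)$ we have $0\leq Z_n\leq CP_n(h,0)$ and $\sup\Mc^n1\geq C^{-1}P_n(h,0)$. By Lemma \ref{lem:rho}, the series $\sum\xi^nZ_n/n$ converges for $|\xi|<1$, and $\Mc$ has an eigenvalue of modulus at least $1$. So $E$ has a zero in the closed unit disc, and the radius of convergence of the series is exactly $1$. By Pringsheim's theorem the series is singular at $\xi=1$. This forces $E(1)=0$.
\end{proof}

\subsection{The line $\Re s=h$}

\begin{prop}\label{prop:line}
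If $y\in\R\setminus\{0\}$, then $\Delta(h+iy,0)\neq0$.
\end{prop}

\begin{proof}
Suppose that $\Mc_{h+iy,0}u=u$ with $u\neq0$. Only the edges with unmarked core contribute, and we discard the other ones. Among the strongly connected components which have a vertex $A$ with $u|_{[A]}\neq0$, choose one, $\mathcal C$, which cannot be reached from the others. Let $K$ be the union of the sets $[A]$ for $A\in\mathcal C$. On $K$, the equation for $u$ involves only the edges of $\mathcal C$. In particular $\mathcal C$ has an edge. From now on all paths are in $\mathcal C$, and $\Mc_{\mathcal C}$ denotes the operator on $C(K)$ defined by the edges of $\mathcal C$ at $(s,z)=(h,0)$.

By the Schauder--Tychonoff theorem there are a probability measure $\nu$ on $K$ and $\lambda>0$ such that $\Mc_{\mathcal C}^*\nu=\lambda\nu$. Since $\lambda^k\leq CP_k(h,0)$, we have $\lambda\leq1$. The support of $\nu$ is stable under the maps $x\mapsto\alpha x$, and for each $k$ the measure $\nu$ is carried by the union of their images with $|\alpha|=k$. As $\mathcal C$ is strongly connected, it follows that $\supp\nu$ meets every $[A]$, $A\in\mathcal C$, and contains every $\alpha^\infty$. It also follows that for each $x\in\supp\nu$, the points $\alpha x$ are dense in $\supp\nu$.

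If $u$ vanished on $\supp\nu$, we would have $|u(\alpha x)|\leq C\theta^{|\alpha|}$ for all $x\in K$. By (\ref{eq:nuclear}) and the equation, $u$ would vanish on $K$, which is false. Integrating $|u|\leq\Mc_{\mathcal C}|u|$ against $\nu$, we therefore find that $\lambda=1$ and that $|u|=\Mc_{\mathcal C}^k|u|$ on $\supp\nu$ for all $k$. If $u(x)=0$ for some $x\in\supp\nu$, then $u$ vanishes at all the points $\alpha x$, hence on $\supp\nu$. So $u$ has no zero on $\supp\nu$.

Let $\alpha$ be a closed path with $k$ edges, and let $T$ be the length of the corresponding closed trajectory. At $x=\alpha^\infty$ there is equality in the triangle inequality for $u(x)=\sum_{|\beta|=k}\phi_\beta(x)u(\beta x)$. So the term $\beta=\alpha$, which is $\e^{-(h+iy)T}u(x)$, is a positive multiple of $u(x)$. Hence $yT\in2\pi\Z$. Finally $\mathcal C$ is not a single cycle, because $\lambda=1$ and $h>0$. It thus has infinitely many primitive cycles, and this contradicts Lemma \ref{lem:generic}.
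\end{proof}

\section{Proof of the main results}\label{sec:proof}

In this section we pass from $\Delta$ to the counting functions. We use the following form of Delange's Tauberian theorem \cite[Th\'eor\`eme III]{Del}. Let $\sum_ic_i\e^{-st_i}$, with $c_i,t_i\geq0$, converge for $\Re s>h>0$ and extend meromorphically across $\Re s=h$. Assume that its only pole on this line is $s=h$, with leading term $A(s-h)^{-k}$, $A>0$, $k\geq1$. Then
\begin{equation}\label{eq:delange}
\sum_{t_i\leq t}c_i\sim\frac{A}{h\,(k-1)!}\,t^{k-1}\e^{ht},\quad t\to\infty.
\end{equation}

\subsection{Proof of Theorem \ref{thm:main}}
By Lemma \ref{lem:zero}, the assumption implies $h>0$. Write $\Delta(s,z)=\sum_j\Delta_j(s)z^j$. By (\ref{eq:smallz}), the series
$$
\eta_n(s)=\sum_{\gamma\in\Pc_{\mathbf B},\ b(\gamma)=n}\e^{-s\tau(\gamma)},\qquad n\geq0,
$$
converge for $\Re s>h$. In particular $\Delta_0$ does not vanish there. By Propositions \ref{prop:zeta} and \ref{prop:line}, $\Delta_0$ has a zero of some order $m\geq1$ at $s=h$, and no other zero on $\Re s=h$. The coefficient of $z^n$ in $-\log\Delta(s,z)$ is the sum of $\eta_n(s)$ and of a series over iterated trajectories, which is holomorphic for $\Re s>h/2$.

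For $n=0$, this shows that $-\eta_0'-\Delta_0'/\Delta_0$ is holomorphic near $\Re s=h$. By (\ref{eq:delange}),
$$
\sum_{b(\gamma)=0,\ \tau(\gamma)\leq t}\tau(\gamma)\sim\frac mh\,\e^{ht},
$$
and a summation by parts gives $N(0,t)\sim m\e^{ht}/(ht)$.

Let $n\geq1$. The coefficient of $z^n$ in $-\log(\Delta/\Delta_0)$ is a polynomial of degree $n$ in the quotients $\Delta_j/\Delta_0$, and its part of degree $n$ is $\frac1n(-\Delta_1/\Delta_0)^n$. So $\eta_n$ extends meromorphically to $\Re s>h-\varepsilon$, its poles are zeros of $\Delta_0$, and the order $k_n\geq0$ of its pole at $h$ is at most $mn$. If $k_n\geq1$, then (\ref{eq:delange}) gives $N(n,t)\sim c_nt^{k_n-1}\e^{ht}$ with $c_n>0$. Suppose that $k_n=0$. We may assume $\varepsilon$ so small that $\Delta_0$ has no zero in $\left]h-\varepsilon,h\right[$. By Landau's theorem the series $\eta_n$ then converges at $h-\varepsilon/2$, so $N(n,t)=O(\e^{(h-\varepsilon/2)t})$.

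If $m=1$, put $c=-\Delta_1(h)/\Delta_0'(h)$. Then
$$
\eta_n(s)=\frac{c^n}{n(s-h)^n}+O\bigl(|s-h|^{1-n}\bigr),\quad s\to h,
$$
and $c\geq0$ because $\eta_1\geq0$ on $\left]h,\infty\right[$. When $c>0$, the last formula of the theorem follows from (\ref{eq:delange}). When $c=0$, it follows from $k_n<n$. \qed

\subsection{Proof of Theorem \ref{thm:pot}}
We mark no obstacle. If $\Pc_{\mathbf B}$ is infinite, the asymptotic formula is the case $n=0$ of Theorem \ref{thm:main}, and the assertions about $\zeta_{\mathbf B}=1/\Delta_0$ were proved above. If $\Gamma=\Z^d$, every unit vector based outside the obstacles generates an orbit. So there are uncountably many orbits, and $X$ is uncountable by Lemma \ref{lem:inj}. Lemma \ref{lem:zero} then gives $h>0$, which is all that the previous proof used. \qed

\end{document}
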